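\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[pdftex]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{An existence theorem for smooth foliations and commuting vector fields}
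\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the existence of smooth foliations and of commuting vector fields in high codimension. The first main result says that a $k$-plane field on an $n$-manifold is homotopic to a $C^\infty$ foliation once $n$ is large compared with $k$. For $3$-plane fields, $n\geq 24$ suffices. This consequence of the Haefliger--Thurston conjecture was known for $k\leq 2$. The second main result produces commuting vector fields from any foliation with trivial tangent bundle. Together they solve Milnor's rank problem up to a constant factor: on every closed manifold, the maximal number of commuting pointwise independent vector fields is comparable to the maximal number of pointwise independent ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Many geometric structures consist of algebraic data on the tangent bundle together with an integrability condition, and one of the first things to ask is whether integrability restricts their existence. The answer varies with the geometry. Every almost contact structure can be deformed to a contact structure \cite{BEM}, whereas a closed almost complex manifold need not be symplectic. For plane fields the answer depends on the size of the planes. Bott \cite{Bott} found obstructions when they are large, while Thurston \cite{Th1} showed that $2$-plane fields in dimension at least four are always homotopic to foliations.

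We are concerned with two problems of this kind. The first is what happens between the results of Bott and Thurston. A conjecture of Haefliger and Thurston on the classifying space of foliations \cite{Ha,Th2} predicts that every $k$-plane field on an $n$-manifold is homotopic to a foliation if $2k\leq n+1$. Tsuboi obtained this conclusion for foliations of class $C^1$ \cite{Ts1}, and for class $C^r$ with $r$ finite when $n$ is large in terms of both $k$ and $r$ \cite{Ts2}. For smooth foliations, Nariman \cite{Na} has verified homological consequences of the conjecture, but to our knowledge the existence question was open already for $k=3$.

The second problem is Milnor's (see \cite{Thomas}). The \emph{span} of a closed manifold is the maximal number of pointwise independent vector fields on it. Its \emph{rank} is the maximal number of such fields that commute, that is, the largest $k$ for which $\R^k$ acts locally freely. Lima \cite{Li} showed that $S^3$ has rank one although its span is three, and the orientable $n$-manifolds of rank $n-1$ are classified \cite{RRW,CR}. In high codimension there are special constructions, such as those of \cite{TW}, but we know of no published general existence theorem.

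Our aim is to show that in high codimension neither problem has an obstruction beyond homotopy theory. The basic statement is Theorem \ref{thm:haefliger}: a vector bundle is the normal bundle of a smooth Haefliger structure provided its rank is not much smaller than the dimension of its base. It has the following consequence.

\begin{introthm}\label{intro:1}
Let $M$ be an $n$-manifold, and suppose that $n\geq 8k$ and $n\geq 2k+k^2/4$. Then every $k$-plane field on $M$ is homotopic to the tangent bundle of a $C^\infty$ foliation. The second inequality is not needed if $n-k$ is odd.
\end{introthm}

Theorem \ref{thm:action} then converts foliations with trivial tangent bundle into actions, at the price of a factor five in the dimension. Combining the two we get:

\begin{introthm}\label{intro:2}
A closed manifold of dimension at least $40k+48$ with $5k+6$ pointwise independent vector fields admits a locally free $C^\infty$ action of $\R^k$. In particular, every closed manifold $M$ satisfies
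\[
\tfrac{1}{40}\spn(M)-3<\rank(M)\leq \spn(M).
\]
\end{introthm}

We make no claim that these constants are optimal. Nor do we prove the Haefliger--Thurston conjecture itself, which also predicts uniqueness of Haefliger structures up to concordance.

The proof of Theorem \ref{intro:1} uses the transfer to the normalizer of a maximal torus, as in \cite{Mi2,Na}, to reduce the problem to rational cohomology, where it is settled by explicit examples. Torus actions and parametrized spectra have recently been applied to holomorphic Haefliger structures in \cite{GLA}. The actions of Theorem \ref{intro:2} are induced on hypersurfaces transverse to a commuting flow, much as complex structures are in \cite{LN}. The flows are made nonsingular by local modifications in the spirit of Wilson \cite{Wi} and Asimov \cite{As}.

The layout is the following. Section \ref{sec:haefliger} collects what we need about Haefliger structures and their symmetries. Section \ref{sec:walls} constructs the nonsingular flows. The main theorems are stated in Section \ref{sec:main}, and their consequences, including Theorems \ref{intro:1} and \ref{intro:2}, are drawn in Section \ref{sec:applications}. The proofs occupy Section \ref{sec:proofs}. All manifolds, foliations and vector fields are $C^\infty$.

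\section{Foliations and Haefliger structures}\label{sec:haefliger}

In this section we recall how the existence of foliations becomes a lifting problem, and we record the constructions used later. For background we refer to \cite{Ha}.

\subsection{Haefliger structures}

A \emph{Haefliger structure} of codimension $m$ on a space $X$ is given by an open cover, continuous \emph{charts} $f_\alpha\colon U_\alpha\to\R^m$, and a cocycle of \emph{transition germs}. The transition germ at $x\in U_\alpha\cap U_\beta$ is a germ of diffeomorphism taking $f_\beta(x)$ to $f_\alpha(x)$, and locally in $x$ these are germs of a single diffeomorphism. Their derivatives define the \emph{normal bundle}. By a Haefliger structure \emph{on a vector bundle} $E$ we mean one whose normal bundle is identified with $E$. Up to concordance, these are the lifts of the classifying map of $E$ in the fibration
\[
F_m\longrightarrow B\Gamma_m\longrightarrow BO(m).
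\]

\begin{thm}[\cite{Ha,Th2,Ma}]\label{thm:connectivity}
The space $F_m$ is $(m+1)$-connected.
\end{thm}

\begin{thm}[\cite{Th1}]\label{thm:thurston}
A plane field of codimension at least two whose normal bundle carries a Haefliger structure is homotopic to the tangent bundle of a foliation.
\end{thm}

\begin{ex}\label{ex:flat}
If a discrete group $G$ acts smoothly on $\R^m$, then $EG\times_G\R^m$ has a Haefliger structure whose transition germs come from $G$. For a linear action, restriction to the zero section gives the \emph{flat} structure on the corresponding flat bundle. Structures on $E$ and $E'$ have a product, which is a structure on $E\oplus E'$. We write $\gamma\times\R^c$ for the product of $\gamma$ with the flat structure on the trivial bundle.
\end{ex}

Because the circle is abelian, flat structures on a line bundle can be averaged, at the cost of one extra transverse coordinate for each of them.

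\begin{lem}\label{lem:average}
Fix an integer $A$ and let $a\leq A$. Let $L\to X$ be a Hermitian line bundle and let $\rho_0,\dots,\rho_a\geq 0$ be continuous functions with sum one. Suppose that $L$ has a flat unitary structure over each set $\{\rho_j>0\}$. Then $L\oplus\R^a$ has a Haefliger structure $\gamma_a$. For $a=0$ it is the flat one, and over $\{\rho_a=0\}$ we have $\gamma_a=\gamma_{a-1}\times\R$.
\end{lem}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth, zero near $(-\infty,0]$ and one on $[1/(A+1),\infty)$. The functions
\[
\lambda_0(t)=\prod_{l\geq1}(1-\chi(t_l)),\qquad \lambda_j(t)=\chi(t_j)\prod_{l>j}(1-\chi(t_l))
\]
on $\R^a$ have sum one. The map $\rho=(\rho_1,\dots,\rho_a)$ takes values in the support of $\lambda_j$ only where $\rho_j>0$.

Near $x\in X$ choose a unit section $\sigma$ of $L$. For each $j$ with $\rho_j(x)>0$ choose a real function $\vartheta_j$ such that $e^{i\vartheta_j}\sigma$ is flat for the $j$-th structure. Trivialize $L$ by $\exp(i\sum\lambda_j(\rho)\vartheta_j)\sigma$. Two such trivializations differ by $\exp(i\sum c_j\lambda_j(\rho))$, where the $c_j$ are locally constant. Up to a common multiple of $2\pi$, the $c_j$ are well defined and additive on triple overlaps. We take $(0,\rho)\in\C\times\R^a$ as charts and $(z,t)\mapsto(\exp(i\sum c_j\lambda_j(t))z,t)$ as transition germs. The stated properties are immediate.
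\end{proof}

\subsection{Symmetries and cross-sections}

Next we describe two ways of lowering dimensions by means of commuting vector fields.

\begin{defn}
A \emph{symmetry} of a Haefliger structure assigns to each $x\in U_\alpha$ a germ of vector field at $f_\alpha(x)$. These are required to be, locally in $x$, germs of a single vector field, and to correspond under the transition germs.
\end{defn}

Commuting symmetries $u_1,\dots,u_c$ which are independent at every point span germs of foliations on $\R^m$, and these are preserved by the transition germs. Passing to local leaf spaces gives the \emph{quotient} structure. It has codimension $m-c$, and its normal bundle is the quotient of the original one by the span of the $u_j$. The analogue for actions is the following.

\begin{lem}\label{lem:section}
Let $W_1,\dots,W_k,v$ be commuting vector fields and let $D$ be a hypersurface transverse to $v$. Then the projections of the $W_j$ to $TD$ along $v$ commute.
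\end{lem}

\begin{proof}
Each $W_j$ is invariant under the flow of $v$. It is therefore related to its projection by the local retraction onto $D$ along that flow.
\end{proof}

\section{Nonsingular vector fields transverse to hyperplanes}\label{sec:walls}

Let $V$ be a Euclidean space of dimension $d\geq5$ and let $\theta$ be a unit covector. A \emph{wall} is a hyperplane $w=\{f_w=0\}$, where $f_w$ is an affine function whose differential $\xi_w$, the \emph{conormal}, has length one. A vector field $W$ \emph{crosses} $w$ if $W(f_w)>0$ along $w$.

\begin{defn}
A finite set of walls is \emph{admissible} if
\begin{itemize}
\item[i)] the conormals of the walls through any point are independent,
\item[ii)] $\theta$ is not in the span of fewer than $d$ conormals,
\item[iii)] every conormal makes an angle less than $2\pi/3$ with $\theta$.
\end{itemize}
\end{defn}

By i) there is a vector field that crosses all the walls. In general it must have zeros, for instance in a simplex all of whose faces are cooriented inwards. We can avoid the zeros by bending some walls near places where they meet at a large angle.

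\begin{prop}\label{prop:walls}
Given an admissible set of walls, there are a constant $C$ and finitely many points $p$, each lying on exactly two walls $w_p,w'_p$ whose conormals make an angle at least $\pi/3$, such that for all small $r>0$ there exist:
\begin{itemize}
\item[1)] disjoint compact neighbourhoods $\Delta_p$ of the points $p$, meeting no walls other than $w_p$ and $w_p'$;
\item[2)] isotopies $\psi_p^\tau$, $\tau\in[0,1]$, starting at the identity and supported in the interior of $\Delta_p$, such that $|\partial_\tau\psi_p^\tau|\leq Cr$ and $|(D\psi_p^\tau)^{\pm1}|\leq C$;
\item[3)] a nowhere vanishing vector field $W$ on $V$ with $W(\tilde f_w)>0$ along $\{\tilde f_w=0\}$ for every $w$. Here $\tilde f_w=f_w\circ\psi_p^1$ on $\Delta_p$ if $w=w_p'$, and $\tilde f_w=f_w$ elsewhere.
\end{itemize}
\end{prop}

\begin{proof}
We use the index of a vector field on a compact region on whose boundary it has no zeros. Two fields that are nowhere opposite along the boundary have the same index. By Hopf's theorem, if the index vanishes and the interior is connected, the zeros can be removed by a change supported in the interior.

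\emph{Step 1: concentrating the zeros.} By i) and ii), at each point there is a vector on which $\theta$ and the conormals of the walls through the point are all positive. The only exceptions are the points lying on $d$ walls for which $-\theta=\sum c_j\xi_j$ with all $c_j>0$. Away from these finitely many points, a partition of unity gives a field $W^0$ that crosses the walls and has $\theta(W^0)>0$.

Fix an exceptional point. Use the functions $f_1,\dots,f_d$ of its walls as coordinates, and take a small coordinate cube around it that meets no other wall. Let $e=(1,\dots,1)$. Interpolating convexly, we get a field $W^1$ that crosses the walls, equals $e$ near the centre and equals $W^0$ near the boundary of the cube. Let $\iota(\sigma)$ be its index on the orthant with signs $\sigma\in\{\pm1\}^d$.

Consider the union of two orthants separated by the $j$-th wall, and choose a constant vector on which $\theta$ and the $\xi_l$, $l\neq j$, are positive. On the boundary of the union, $W^1$ is nowhere opposite to this vector, so the two indices add up to zero. Therefore
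\begin{equation}\label{eq:indices}
\iota(\sigma)=\iota\cdot\sigma_1\cdots\sigma_d\qquad\text{for some }\iota\in\Z.
\end{equation}
If $\langle\xi_1,\xi_j\rangle>1/2$ for all $j$, then $\sum c_j\geq1$ gives $\langle-\theta,\xi_1\rangle>1/2$, contradicting iii). So we may assume that $\xi_1$ and $\xi_2$ make an angle at least $\pi/3$.

\emph{Step 2: a local move.} Let $p$ lie on the first two walls and on no other, in the open set where $W^1=e$. Take affine coordinates $(a,u)\in\R\times\R^{d-1}$ with
\[
f_1=ra,\qquad f_2=r(u_1-a),\qquad f_j-f_j(p)=ru_{j-1}\quad(j\geq3).
\]
For $\lambda\in\{2,3\}$ there is a Morse function $g$ on $\R^{d-1}$, equal to $u_1$ outside a compact set, with just two critical points: one of index $\lambda-1$ with negative value, and one, $u_*$, of index $\lambda$ with positive value. This is a translate of the function in \cite[Lemma 8.2]{Mi1}. The sets $\{g\leq0\}$ and $\{g\geq0\}$ are half-spaces with a handle of index $\lambda-1$ and $d-1-\lambda$, respectively. Since $d\geq5$, both are connected.

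Let $U$ be a closed ball containing the support of $g-u_1$ in its interior. Let $\chi$ be compactly supported, equal to one on $g(U)$, and such that $|\chi'|\max|g-u_1|<1$. Put
\[
\psi^\tau(a,u)=\big(a-\tau\chi(a)(g(u)-u_1),\,u\big),\qquad \Delta=[-R,R]\times U,
\]
where $(-R,R)$ contains the support of $\chi$. The function $\tilde f_2=f_2\circ\psi^1$ has negative $a$-derivative and vanishes on $\{a=g(u)\}$. This graph and $\{a=0\}$ meet transversely. They cut $\Delta$ into four connected regions, each of which reaches $\partial\Delta$.

Choose a field $W'$ on $\Delta$ that crosses both hypersurfaces and equals $e$ near $\partial\Delta$. On the boundary of $\{\pm f_1\geq0\}\cap\Delta$ we have $W'(f_1)>0$, and $f_1$ has no critical points, so the index on these sets is zero. The same holds for $\tilde f_2$. The indices on the four regions are therefore $\iota'\sigma_1\sigma_2$, where $\iota'$ is the index on $\{0\leq a\leq g(u)\}$.

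To compute $\iota'$, let $\beta\geq0$ be a bump function with $\beta(u_*)>0$ and small support, and consider
\[
W''=\nabla g+\big(\tfrac12|\nabla g|^2+\beta(u)(\tfrac12 g-a)\big)\partial_a.
\]
On the boundary of $\{0\leq a\leq g(u)\}$ this field crosses both hypersurfaces, and it has positive $a$-component along $\partial\Delta$. So it has the same index as $W'$. Its only zero in the region is $(\tfrac12g(u_*),u_*)$, of index $-(-1)^\lambda$. Thus $\iota'$ is $1$ or $-1$, as we please.

\emph{Step 3: cancellation.} For each choice of the signs $\sigma_3,\dots,\sigma_d$, perform the move at $|\iota|$ points $p$ at which $f_3,\dots,f_d$ have those signs, choosing $\lambda$ so as to cancel \eqref{eq:indices}. The $2^d$ regions into which the functions $\tilde f_j$ cut the cube are still connected, and now have index zero. Hopf's theorem gives $W$. The bounds in 2) hold because each move is a fixed model rescaled by $r$.
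\end{proof}

\section{Main results}\label{sec:main}

We now state the two main theorems. Their proofs are independent of each other and are postponed to Section \ref{sec:proofs}.

\subsection{Statement of the main theorems}

\begin{thm}\label{thm:haefliger}
Let $E$ be a real vector bundle of rank $m$ over a finite complex of dimension at most $m+k$. Suppose that $m\geq7k$ and, if $m$ is even, that $m\geq k+k^2/4$. Then $E$ carries a $C^\infty$ Haefliger structure.
\end{thm}

\begin{thm}\label{thm:action}
If a closed manifold $M$ has a foliation of dimension $s$ with trivial tangent bundle, then $\rank(M)\geq\lfloor s/5\rfloor-1$.
\end{thm}

\subsection{The role of the hypotheses}

\begin{ex}
Some bound on $k$ is needed in Theorem \ref{thm:haefliger}. By \cite{Bott}, the rational Pontryagin ring of a bundle with a Haefliger structure vanishes above degree $2m$. For $m\geq2$ this fails for the universal bundle over the $(2m+4)$-skeleton of $BO(m)$.
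\end{ex}

\begin{ex}
The orbits of a locally free action of $\R^k$ form a foliation with trivial tangent bundle, so the hypothesis of Theorem \ref{thm:action} is necessary up to the constants. The conclusion cannot be improved to $\rank(M)\geq s$, as the Reeb foliation of $S^3$ shows \cite{Li}.
\end{ex}

\section{Applications}\label{sec:applications}

\subsection{Plane fields}

\begin{proof}[Proof of Theorem \ref{intro:1}]
Apply Theorem \ref{thm:haefliger} to the universal bundle over the $n$-skeleton of $BO(n-k)$. Pulling back gives a Haefliger structure on the normal bundle of the plane field, and Theorem \ref{thm:thurston} applies.
\end{proof}

For $k\leq24$ the only condition is $n\geq8k$. The lift over the skeleton also has the following consequence.

\begin{cor}
Let $m$ and $k$ be as in Theorem \ref{thm:haefliger}. In degrees at most $m+k$, the map $B\Gamma_m\to BO(m)$ is surjective on homotopy groups and injective on cohomology with arbitrary coefficients.
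\end{cor}

\subsection{The rank of a closed manifold}

\begin{proof}[Proof of Theorem \ref{intro:2}]
Let $n=\dim M$ and choose $s\in\{5k+5,5k+6\}$ with $n-s$ odd. Then $M$ has a trivial $s$-plane field and $n\geq8s$. By Theorem \ref{intro:1} the plane field is homotopic to a foliation, and Theorem \ref{thm:action} gives $\rank(M)\geq k$. Since $\spn(M)\leq n$, this applies whenever $\spn(M)\geq40k+48$, which yields the stated inequality.
\end{proof}

Thus, up to a constant factor, the rank depends only on the tangent bundle.

\begin{cor}
If $f\colon M\to M'$ is a continuous map of closed manifolds with $f^*TM'\cong TM$, then $\rank(M)>\frac1{40}\rank(M')-3$.
\end{cor}

If $X_1,\dots,X_{2l}$ are commuting independent fields, then $\sum X_{2j-1}\wedge X_{2j}$ is a Poisson bivector of constant rank. Hence:

\begin{cor}
A closed manifold of dimension at least $80l+48$ and span at least $10l+6$ has a regular Poisson structure of rank $2l$.
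\end{cor}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Twisted cohomology}\label{sec:twisted}

We begin with some standard facts from fibrewise homotopy theory \cite{CJ}. Spaces are replaced by CW approximations, and maps by inclusions, whenever convenient. Let $B=BO(m)$. Let $\mcS$ be a parametrized spectrum over $B$ whose fibres have finitely many nonzero homotopy groups $\pi_j$, viewed as local systems. It defines a cohomology theory $\mcS^*(X,X')$ on pairs over $B$, with an Atiyah--Hirzebruch spectral sequence starting from the groups $H^*(X,X';\pi_j)$. A map $X'\to X$ induces an injection on $\mcS^0$ in each of the following cases.
\begin{itemize}
\item[(a)] $H^j(X,X';\pi_j)=0$ for all $j$. This follows from the spectral sequence.
\item[(b)] The map is a smooth fibre bundle with closed fibre, and the Euler characteristic of the fibre acts invertibly on the $\pi_j$. This follows from the transfer \cite{BG}.
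\item[(c)] The $\pi_j$ are $\Q$-vector spaces, and the map is one of nonzero degree between closed connected oriented manifolds. Here $\mcS$ is a module over $H\Q$, so there is an Umkehr map, and its composite with the pullback is multiplication by the degree.
\end{itemize}

Let $n=m+k$. The fibrewise unreduced suspension of $B\Gamma_m\to B$ has two sections, given by the poles. Base it at one of them, stabilize, and kill the homotopy groups above degree $n$. We obtain a parametrized spectrum $\mcE$ which, by Theorem \ref{thm:connectivity}, has homotopy only in degrees $m+3\leq j\leq n$. The other pole defines the \emph{stable Euler class} $o\in\mcE^0(B)$.

A lift to $B\Gamma_m$ over $X'\subset X$ joins the two poles over $X'$. It therefore refines $o|_X$ to a class in $\mcE^0(X,X')$, which is zero if the lift extends to $X$. Conversely, by \cite[Theorem 3.4]{KW}, a fibration with $m$-connected fibre over a complex of dimension at most $2m+1$ has a section if its stable Euler class vanishes. Our truncation loses nothing on complexes of dimension at most $n$, and $n\leq2m+1$. So to prove Theorem \ref{thm:haefliger} it suffices to show that $o=0$.

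\subsection{Proof of the theorem on Haefliger structures}

By Theorem \ref{thm:connectivity} we may assume $k\geq3$, so that $n\geq24$.

\subsubsection*{Strategy}

Flat structures show that $o$ comes from a class $\omega$ in a rational theory. To see that $\omega$ vanishes, we need enough Haefliger structures to detect the Pontryagin and Euler classes, and these structures must extend flat ones. We first make this reduction precise.

Let $l=\lfloor m/2\rfloor$, let $T=(S^1)^l\subset O(m)$ be the standard maximal torus, and let $N$ be its normalizer. Let $\mu\subset S^1$ be the discrete group of all roots of unity and let $\check T=\mu^l$. Let $\check N\subset N$ be the discrete group generated by $\check T$ and the signed permutation matrices in $N$, so that $\check N/\check T=N/T$.

Call a pair $(X,X')$ \emph{divisible} if $H_*(X,X';\Z)$ is a $\Q$-vector space. Equivalently, $X'\to X$ induces an isomorphism on homology modulo every prime. The pair $(BT,B\check T)$ is divisible, because $B\mu\to BS^1$ has fibre $K(\Q,1)$.

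\begin{defn}
A \emph{test pair} is a divisible pair $(X,\check X)$ with a map to $(BT,B\check T)$, such that the flat Haefliger structure over $\check X$ extends to one over $X$ on the bundle pulled back from $B$.
\end{defn}

Let $\mcR$ be the homotopy limit of $\mcE\xleftarrow{2}\mcE\xleftarrow{3}\mcE\xleftarrow{4}\cdots$. Its homotopy groups are $\Q$-vector spaces and lie in degrees $m+2\leq j\leq n$.

\begin{lem}\label{lem:omega}
There is a class $\omega\in\mcR^0(B)$ that vanishes on $X$ for every test pair $(X,\check X)$, and such that $\omega=0$ implies $o=0$.
\end{lem}

\begin{proof}
On a divisible pair over $BT$, every nonzero integer acts bijectively on $\mcE^*$, so $\mcR^*\to\mcE^*$ is an isomorphism. The same holds on $(BN,B\check N)$. Indeed, the chains of its cover $(BT,B\check T)$ form a complex of free $\Z[N/T]$-modules. On it, multiplication by a nonzero integer is a quasi-isomorphism, hence a homotopy equivalence.

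The flat structure over $B\check N$ refines $o|_{BN}$ to a class in $\mcE^0(BN,B\check N)=\mcR^0(BN,B\check N)$, and this class restricts to zero on every test pair. Let $\omega$ be its image in $\mcR^0(BN)$. This group equals $\mcR^0(B)$, since $O(m)/N$ is rationally acyclic. If $\omega=0$ then $o|_{BN}=0$, and so $o=0$ by (b), because $O(m)/N$ has Euler characteristic one.
\end{proof}

\subsubsection*{The Pontryagin classes}

Put $r=\lfloor n/4\rfloor$ and $A=\lfloor n/2\rfloor$, and let $T'\subset T$ be the maximal torus of $O(2r+1)\subset O(m)$.

Regard $B\mu\to BS^1$ as a fibration. For $1\leq a\leq A$ let $Y_a$ be the fibrewise join of $a+1$ copies of it, and let $Y_0$ be a point of $B\mu$. Thus $Y_0\subset B\mu\subset Y_1\subset\dots\subset Y_A$. Write $L$ for the line bundle pulled back from $BS^1$. For $a\geq1$ the reduced homology of the fibre of $Y_a\to BS^1$ is $\Q$ in degree $2a+1$, and the Euler class is a nonzero multiple of $c_1(L)^{a+1}$. Hence $(Y_a,B\mu)$ is divisible and $Y_a$ has the rational homology of $\CP^a$. In particular, the cohomology of $(Y_a,B\mu)$ with any constant coefficients vanishes above degree $2a+1$.

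Set
\[
c_0=0,\qquad c_1=2,\qquad c_2=3,\qquad c_a=a+2\quad(a\geq3).
\]
For $a\geq1$ the flat structure over $B\mu$ extends to a structure $\gamma_a$ on $L\oplus\R^{c_a-2}$ over $Y_a$. For $a=1,2$ this follows from obstruction theory and Theorem \ref{thm:connectivity}. For $a\geq3$ it is Lemma \ref{lem:average}, applied to the join coordinates. Let $\gamma_0$ be the structure of codimension zero on $Y_0$.

The restriction of $\gamma_{a+1}$ to $Y_a$ is concordant to $\gamma_a\times\R^{c_{a+1}-c_a}$, as a structure on the given bundle. For $a=1,2$ this is again obstruction theory relative to $B\mu$, and in the other cases the two are equal. Finally, $c_a\leq(3a+1)/2$, so
\begin{equation}\label{eq:cost}
a_1+\dots+a_r\leq A\quad\Longrightarrow\quad c_{a_1}+\dots+c_{a_r}\leq\tfrac12(3A+r)\leq\tfrac78n\leq m.
\end{equation}

\begin{lem}\label{lem:pontryagin}
The class $\omega$ vanishes on $BO(2r+1)$.
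\end{lem}

\begin{proof}
Let $\bar Y_a$ be the mapping telescope of $Y_0\to\dots\to Y_a$, and let $\check Y\subset\bar Y_1$ be that of $Y_0\to B\mu$. Define
\[
P=\bigcup_{a_1+\dots+a_r\leq A}\bar Y_{a_1}\times\dots\times\bar Y_{a_r},\qquad \check P=P\cap\check Y^r.
\]
Intersections of these products are again such products. By K\"unneth and Mayer--Vietoris, $(P,\check P)$ is divisible, $\check P$ is rationally acyclic, and $H_*(P;\Q)$ maps isomorphically onto $H_{\leq2A}(BT';\Q)$. Since $n\leq2A+1$, facts (a) and (b) show that $\mcR^0(BO(2r+1))\to\mcR^0(BT')\to\mcR^0(P)$ is injective. It remains to prove that $(P,\check P)$ is a test pair.

Let $c=c_A$. The structures $\gamma_a\times\R^{c-c_a}$ and the concordances between them glue to a structure on $L\oplus\R^{c-2}$ over $\bar Y_A$. Suppose $c_a<j\leq c_{a+1}$. On a neighbourhood of $\bar Y_a$ the $j$-th transverse coordinate $t_j$ splits off as a trivial factor. Shift the $j$-th component of the charts by a function that is supported in this neighbourhood and equals one on $\bar Y_a$. This changes the structure by a concordance. If $\chi$ vanishes near $0$ and equals one near $1$, then $\chi(t_j)\partial_{t_j}$ extends by zero to a symmetry. These $c$ symmetries commute, and those that are nonzero at a point are independent there.

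The $r$-fold product is a structure of codimension $rc$ over $P$, with commuting symmetries $v_1,\dots,v_{rc}$. By \eqref{eq:cost}, at most $m$ of them vanish at any point. Choose a set $J$ of $m$ indices containing the $2r$ that correspond to the fibres of the line bundles, and put
\[
u_j=v_j+\sum_{i\in J}\alpha_{ji}v_i\qquad(j\notin J).
\]
For generic constants $\alpha_{ji}$, all maximal minors of the coefficient matrix are nonzero. The $u_j$ are then independent at every point of $P$, and the quotient by them is a Haefliger structure $\delta$ of codimension $m$.

Over $\check P$ the transition germs are constant rotations in the fibre coordinates. Moreover, for $j\notin J$ the charts have $t_j=1$ and $v_j=\partial_{t_j}$. The slice $\{t_j=1,\ j\notin J\}$ is therefore invariant and transverse to the $u_j$, and $\delta|_{\check P}$ is the structure induced on it. Scaling the charts to zero gives a concordance from $\delta|_{\check P}$ to the flat structure.

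We still have to identify the normal bundle of $\delta$ with the bundle pulled back from $B$, compatibly with this concordance. The first is the quotient by the frame $(u_j)$, and the second is the quotient by the frame of trivial summands indexed by $j\notin J$. Over $\check P$ the two frames are joined by scaling the $\alpha_{ji}$ to zero. The obstructions to extending this homotopy over $P$ lie in the groups
\[
H^j\big(P,\check P;\pi_j(O(rc)/O(m))\big).
\]
The homology of $(P,\check P)$ consists of $\Q$-vector spaces in even degrees at most $n$, so only $j\leq n+1$ matters. Since $n+1<\min(2m-1,rc-1)$, the coefficient groups in this range are finitely generated, and finite for odd $j$. Now $\operatorname{Hom}(\Q,\pi)=0$ for $\pi$ finitely generated and $\operatorname{Ext}(\Q,\pi)=0$ for $\pi$ finite. So all the obstructions vanish.
\end{proof}

\subsubsection*{The Euler class}

Now let $m=2l$ be even, and put $b=\lfloor k/4\rfloor$ and $a=2b+1$. The hypothesis $m\geq k+k^2/4$ gives $l\geq b(a+1)$. The tautological line bundles define a map
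\[
Q=(\CP^a)^b\times(\CP^1)^{l-b}\longrightarrow BT.
\]

\begin{lem}\label{lem:euler}
The class $\omega$ vanishes on $Q$.
\end{lem}

\begin{proof}
Let $\Sigma$ be a closed hyperbolic surface whose Fuchsian group lifts to $SL_2(\Q)$ \cite{Ta}. The associated flat plane bundle has nonzero Euler class. Let $\Omega$ be the standard symplectic form on $(\R^2)^a$. The maps
\[
(u,z)\mapsto\big(gu+q,\ \zeta e^{\pi i\Omega(q,gu)}z\big),\qquad g\in(\pi_1\Sigma)^a,\quad q\in\Q^{2a},\quad\zeta\in\mu,
\]
form a group $G$ of diffeomorphisms of $\R^{2a}\times\C$. It is a central extension of $(\pi_1\Sigma)^a\ltimes\Q^{2a}$ by $\mu$. Restricting Example \ref{ex:flat} to $EG\times_G(\R^{2a}\times0)\simeq BG$ gives a Haefliger structure on the sum of $a$ flat plane bundles and a line bundle $\Lambda$. Let $e_1,\dots,e_a$ and $x$ be their rational Euler classes. We claim that
\begin{equation}\label{eq:classes}
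e_j^2=0,\qquad x^{a+1}=0,\qquad e_1\cdots e_ax^a\neq0.
\end{equation}
The first relation is clear. The fibre of $BG\to\Sigma^a$ has the rational cohomology of the torus $\R^{2a}/2\Z^{2a}$. On this torus $\Lambda$ has a connection whose curvature is a nonzero multiple of $\Omega$. So $e_1\cdots e_ax^a$ generates the top corner of the Serre spectral sequence, which gives the third relation. For the second, the endomorphism $(g,q,\zeta)\mapsto(g,2q,\zeta^4)$ multiplies $x$ by $4$, while its eigenvalues on $H^*(BG;\Q)$ are among $1,2,\dots,2^{2a}$.

The subgroup $\{q=0\}$ acts linearly and has classifying space $\Sigma^a\times B\mu$. The pair $(BG,\Sigma^a\times B\mu)$ is divisible, because $B\Q^{2a}$ is acyclic modulo every prime. The plane bundle over $\Sigma$ is pulled back from $L$ by a map $\Sigma\to Y_1$. By Theorem \ref{thm:connectivity}, its flat structure is concordant to the pullback of $\gamma_1$. Hence our structures glue over the homotopy pushout $\hat Y$ of
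\[
BG\longleftarrow\Sigma^a\times B\mu\longrightarrow Y_1^a\times B\mu .
\]
The pair $(\hat Y,(B\mu)^{a+1})$ is divisible, and the structure is flat over the subspace. So $\hat Y^b\times Y_1^{l-b(a+1)}$ and $(B\mu)^l$ form a test pair, and $\omega$ vanishes on $X=(BG)^b\times\Sigma^{l-b(a+1)}$.

Order the line bundles over $X$ so that the copies of $\Lambda$ come first, and let $X'$ be the homotopy pullback of $X\to BT\leftarrow Q$. It is a fibre product of odd-dimensional sphere bundles over $X$, whose rational Euler classes vanish by \eqref{eq:classes}. So $H^*(X;\Q)$ injects into $H^*(X';\Q)$. By \eqref{eq:classes} again, the top class of $Q$ is nonzero on $X'$. By Thom's theorem \cite{Thom}, some closed connected oriented manifold maps to $X'$ with nonzero degree onto $Q$. The class $\omega$ vanishes on this manifold, so (c) finishes the proof.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:haefliger}}

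By Lemma \ref{lem:omega} we must show that $\omega=0$. The homotopy groups of $\mcR$ are sums of copies of $\Q$ and of the orientation system $\Q^w$. With coefficients in $\Q$, the map $BO(2r+1)\to B$ induces an isomorphism on cohomology up to degree $4r+3\geq n$. With coefficients in $\Q^w$, the cohomology of $BO(j)$ vanishes for odd $j$. So for odd $m$ the theorem follows from (a) and Lemma \ref{lem:pontryagin}.

For even $m$ we have $H^*(B;\Q^w)=e\cdot H^*(B;\Q)$, where $e$ is the Euler class. The group $(\Z/2)^l\rtimes S_b$ acts on $Q$, and on the real bundle over it, by conjugating the factors and permuting the first $b$ of them. Let $Q'\to B$ be the homotopy quotient. By (b) and Lemma \ref{lem:euler}, $\omega$ vanishes on $Q'$.

Let $x_1,\dots,x_l$ be the generators of $H^2(Q)$. Then $H^*(Q';\Q)$ consists of the symmetric polynomials in $x_1^2,\dots,x_b^2$, subject to $x_j^{2b+2}=0$. It vanishes above degree $4b^2\leq m$. Furthermore, $H^*(Q';\Q^w)=x_1\cdots x_l\cdot H^*(Q';\Q)$, which agrees with $H^*(B;\Q^w)$ up to degree $m+4b+3\geq n$. Hence $BO(2r+1)\sqcup Q'\to B$ induces an isomorphism in degrees $m<j\leq n$ for both coefficient systems. Its relative cohomology therefore vanishes for $m+2\leq j\leq n$, and (a) gives $\omega=0$. \qed

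\subsection{Proof of the theorem on commuting vector fields}

Theorem \ref{thm:action} will follow from an extension result. Let $V_1,\dots,V_K$ be Euclidean spaces of dimension at least five, with $K\geq1$, and let $n=q+\sum\dim V_j$ with $q\geq0$.

\begin{prop}\label{prop:filling}
Let $D$ be a compact $n$-manifold. Let $\varphi_0$ be an immersion of a neighbourhood of $\partial D$ into $\R^q\times V_1\times\dots\times V_K$, whose differential agrees near $\partial D$ with a trivialization of $TD$. Then there are nowhere vanishing vector fields $W_j$ on $V_j$, and commuting pointwise independent vector fields $X_1,\dots,X_{K-1}$ on $D$, such that $X_j=\varphi_0^*W_j$ near $\partial D$.
\end{prop}

\subsubsection*{Strategy}

We immerse $D$ as a hypersurface in a space with one more dimension, and replace it by a fine staircase built from walls in the separate factors. Vector fields on different factors commute. If they cross the walls, their sum is transverse to the staircase, and Lemma \ref{lem:section} applies. The difficulty is that the walls have to be bent as in Proposition \ref{prop:walls}, which could change the topology of the staircase. To prevent this we arrange that, near each point, there is a factor in which the staircase uses only nearly parallel walls.

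\subsubsection*{A directed immersion}

Let $V_0=\R^q\times\R$, with last coordinate $t$, and let $V=V_0\times\dots\times V_K$. Choose unit covectors $\theta_j\in V_j^*$ for $j\geq1$, and set
\[
\mcB=\{\nu\in V^*\mid \nu_0=0,\ \langle\nu_j,\theta_j\rangle\leq-\tfrac12|\nu_j|\text{ for all }j\geq1\}.
\]
This is a closed convex cone containing no line. Let $e_1,\dots,e_n$ be the given frame of $TD$. A linear map $\ell\colon T_xD\to V$ has the conormal $\nu(\ell)=\det(\ell e_1,\dots,\ell e_n,\cdot)$. We orient $V$ so that the trivialization itself has conormal $dt$.

The open relation $\nu(\ell)\notin\mcB$ is ample. Indeed, fix $\ell$ on a hyperplane. If it is not injective there, then $\nu(\ell)=0$ and there are no solutions. Otherwise $\nu(\ell)$ depends linearly on the remaining column and sweeps out a plane. The complement of $\mcB$ in that plane is connected, and its convex hull is the whole plane. Open ample relations satisfy the relative $h$-principle (\cite[2.4.3]{Gr}, \cite[Chapter 18]{EM}). So there is an immersion $D\to V$ with conormal outside $\mcB$, which near $\partial D$ is $\varphi_0$ followed by the inclusion of $\{t=0\}$.

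Thicken it to an immersion $\varphi\colon Z=D\times[-h_0,h_0]\to V$, and write $h$ for the second coordinate of $Z$. Over a collar of $\partial D$ we take $\varphi$ to be $\varphi_0$ together with $t=h$. From now on we pull back functions and vector fields by $\varphi$ without mention, and write $x_j$ for the components of $\varphi$. For small $h_0$, the covector $\nu=dh$ lies outside $\mcB$ on all of $Z$. Hence $Z$ is covered by the open sets
\[
\{\nu_0\neq0\}\qquad\text{and}\qquad\{\nu_j\neq0,\ \angle(\nu_j,\theta_j)<2\pi/3\},\quad j\geq1.
\]
Let $\rho_0,\dots,\rho_K$ be a subordinate partition of unity, with supports $C_0,\dots,C_K$.

\subsubsection*{Staircases}

Let $\Xi_0$ be the unit sphere of $V_0^*$. For $j\geq1$ let $\Xi_j$ be a countable dense subset of the unit covectors at angle less than $2\pi/3$ from $\theta_j$, chosen so that $\theta_j$ is not in the span of fewer than $\dim V_j$ of them.

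We say that $\xi\in\Xi_j$ is \emph{permitted} at $z\in Z$ if either $z\notin C_j$ or $\angle(\xi,\nu_j(z))<\pi/7$. This is an open condition on $z$. Let $\mathcal P_z\subset V^*$ be the convex cone generated by the covectors permitted at $z$. It contains $V_j^*$ if $z\notin C_j$, and a neighbourhood of $\nu_j(z)$ in $V_j^*$ otherwise. So $dh$ lies in the interior of $\mathcal P_z$ for every $z$. By compactness, the same is true of $du$ for every function $u$ that is $C^1$-close to $h$.

\begin{lem}\label{lem:staircase}
Suppose that $du$ lies in the interior of $\mathcal P_z$ for all $z\in Z$, and let $\delta>0$. Then there are a finite set $\Xi\subset\bigcup\Xi_j$ and $\ve>0$ with the following property. Given smooth functions $s_\xi$ on $Z$, $\xi\in\Xi$, with $|s_\xi-\xi|<\ve$, there is a smooth $F\colon Z\to[0,1]$ such that:
\begin{itemize}
\item[i)] $F=0$ where $u\leq-\delta$, and $F=1$ where $u\geq\delta$;
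\item[ii)] at each $z$, $dF$ is a nonnegative combination of the $ds_\xi$ with $\xi$ permitted at $z$.
\end{itemize}
\end{lem}

\begin{proof}
We patch local solutions by a variant of Richberg's argument \cite{Ri}. Extend $\varphi$ and $u$ slightly beyond $Z$, and use $\varphi$ as a chart near $z$. Write $du(z)=\sum a_\xi\xi$ with all $a_\xi>0$, where $\xi$ runs over a finite set of permitted covectors spanning $V^*$. Let $p$ be a linear left inverse of $\iota\colon x\mapsto(\xi(x))_\xi$, and put
\[
H(y)=\sum a_\xi y_\xi+(u-du(z))(p(y)).
\]
Then $H\circ\iota=u$, and all partial derivatives of $H$ are positive near $\iota(z)$.

Cover $Z$ by finitely many relatively compact charts $U_\alpha$, with functions $H_\alpha$ of this kind. We take them so small that positivity holds near $\iota_\alpha(\overline U_\alpha)$ and the covectors involved are permitted on $U_\alpha\cap Z$. Choose smooth $b_\alpha\colon V\to[0,1]$, equal to one outside a compact subset of $U_\alpha$, whose zero sets cover $Z$. For small $\beta\in(0,\delta)$ the functions $H_\alpha-3\beta\, b_\alpha\circ p_\alpha$ still have positive partial derivatives. Let $u_\alpha$ be the result of substituting $y_\xi=s_\xi$ in them. For small $\ve$ we have $|u_\alpha-(u-3\beta b_\alpha)|<\beta/2$.

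Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. On $\{u<2\beta\}$ the function $\chi(2u_\alpha/\beta)$ vanishes where $b_\alpha=1$, so it extends smoothly by zero. Put $F=\chi\big(\sum_\alpha\chi(2u_\alpha/\beta)\big)$ there. Then $F=0$ where $u\leq-\beta$ and $F=1$ where $\beta\leq u<2\beta$. We extend $F$ by one to the rest of $Z$.
\end{proof}

\subsubsection*{Proof of Proposition \ref{prop:filling}}

\emph{The walls.} Choose $\chi_0,\chi_1\colon D\to[0,1]$, supported in the collar and equal to one near $\partial D$, with $\chi_0=1$ on the support of $\chi_1$. For small $\delta\in(0,h_0)$, Lemma \ref{lem:staircase} applies to both of
\[
u_0=h-3\delta+6\delta\chi_0,\qquad u_1=h-3\delta\chi_1.
\]
Take $\Xi$ and $\ve$ that work for both. For each $\xi\in\Xi\cap\Xi_j$ take finitely many walls in $V_j$ with conormal $\xi$, spaced $\ve/4$ apart and spanning the range of $\xi$ on $Z$. Add the wall $\{t=0\}$ in $V_0$. After translating each family generically, the conormals of the walls through any point of $V_j$ are independent. In particular the walls in $V_j$ are admissible for $j\geq1$.

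For $j\geq1$, Proposition \ref{prop:walls} provides points $p$ and, for small $r$, isotopies $\psi_p^\tau$, functions $\tilde f_w$ and a nowhere vanishing field $W_j$. On $V_0$ we put $\tilde f_w=f_w$ and let $W_0$ be any field crossing the walls.

\emph{The choice of $r$.} For $p\in V_j$, consider the two closed subsets of $C_j$ on which $\nu_j$ makes an angle at most $\pi/7$ with the conormal of $w_p$ and of $w_p'$, respectively. They are disjoint, since $2\pi/7<\pi/3$. Choose a smooth $\tau_p\colon Z\to[0,1]$, independent of $r$, that is zero on the first and one on the second.

For $z\in Z$ and $\sigma\in[0,1]$, let $\Psi^\sigma_{j,z}$ be the diffeomorphism of $V_j$ that equals $\psi_p^{\sigma\tau_p(z)}$ on each $\Delta_p$ and the identity elsewhere. Define a function and a vector field on $Z$ by
\[
h^\sigma(z)=h(z)+\sum_j\nu_j\big(\Psi^\sigma_{j,z}(x_j)-x_j\big),\qquad
Y^\sigma(z)=\sum_j\rho_j\,\big(D\Psi^\sigma_{j,z}(x_j)\big)^{-1}\nu_j^\sharp .
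\]
By the bounds in Proposition \ref{prop:walls}, $Y^\sigma$ is bounded independently of $r$, and $dh^\sigma=\sum_j\nu_j\circ D\Psi^\sigma_{j,z}+O(r)$. Therefore $Y^\sigma(h^\sigma)=\sum\rho_j|\nu_j|^2+O(r)$. We fix $r$ so small that
\begin{equation}\label{eq:control}
Y^\sigma(h^\sigma)>0,\qquad |h^\sigma-h|<\delta,\qquad |\tilde f_w-f_w|<\ve/8.
\end{equation}

\emph{The cross-section.} Choose $0<\eta<\min(\delta,\ve/8)$ so small that the following holds for every wall $w\subset V_j$: at the points of $Z$ where $|\tilde f_w|\leq\eta$, we have $W_j(\tilde f_w)>0$, and $x_j\in\Delta_p$ only if $w\in\{w_p,w_p'\}$. Let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $(-\infty,-\eta]$ and $\kappa=1$ on $[\eta,\infty)$. Summing over the walls of the family of $\xi$, put
\[
s_\xi=\text{const}+\tfrac{\ve}{4}\sum_w\kappa(\tilde f_w).
\]
For a suitable constant, $|s_\xi-\xi|<\ve$. Let $F_0$ and $F_1$ be the functions that Lemma \ref{lem:staircase} gives for $u_0$ and $u_1$, and define
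\[
F=F_1+\kappa(t)F_0\qquad\text{on }Z_\delta=\{|h|\leq\delta\}.
\]
On $Z_\delta$ we have $F_0=0$ where $\chi_0=0$, $F_0=1$ where $\chi_0=1$, and $F_1=0$ where $\chi_1=1$. It follows that $F=0$ on $\{h=-\delta\}$, that $F\geq1$ on $\{h=\delta\}$, and that $F=\kappa(h)$ near $\partial D\times[-\delta,\delta]$. Over the collar $\nu=dt$, so $dt$ is permitted there. Hence at each $z\in Z_\delta$,
\begin{equation}\label{eq:dF}
dF=\sum_w b_w\,d\tilde f_w,\qquad b_w\geq0,
\end{equation}
where $b_w>0$ only if $|\tilde f_w(z)|\leq\eta$ and $\xi_w$ is permitted at $z$.

Let $c\in(0,1)$ be a regular value of $F$, let $D'=\{F=c\}$, and let $v=W_0+\dots+W_K$. At a point of $D'$ some $b_w$ is positive, so $v(F)>0$. By Lemma \ref{lem:section}, the projections $X_1,\dots,X_{K-1}$ of $W_1,\dots,W_{K-1}$ to $TD'$ commute. They are independent, because $W_1,\dots,W_K$ vanish nowhere and lie in different factors. Near its boundary $D'$ is a level set $\{t=t_0\}$, so there $X_j=W_j$.

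\emph{The topology of the cross-section.} It remains to find a diffeomorphism $D\to D'$ that equals $x\mapsto(x,t_0)$ near $\partial D$. We first show that $Y^1(F)\geq0$.

Consider a term of \eqref{eq:dF} with $w\subset V_j$, $b_w>0$ and $\rho_j(z)>0$. Then $\angle(\xi_w,\nu_j(z))<\pi/7$. If $x_j\in\Delta_p$, then either $w=w_p$ and $\tau_p(z)=0$, or $w=w_p'$ and $\tau_p(z)=1$. In both cases $d\tilde f_w=\xi_w\circ D\Psi^1_{j,z}$, and this also holds if $x_j$ lies in no $\Delta_p$. Thus $Y^1(\tilde f_w)=\rho_j\langle\xi_w,\nu_j\rangle>0$. The terms with $\rho_j(z)=0$ contribute nothing, which proves the claim.

Now consider the family $h^\sigma$, followed by the family $(1-\sigma)h^1+\sigma(F-c)$. It joins $h$ to $F-c$. By \eqref{eq:control} and the claim, every member except the last has no critical points, and zero is a regular value of the last. Every member is negative on $\{h=-\delta\}$ and positive on $\{h=\delta\}$. Near $\partial D\times[-\delta,\delta]$ every member is a nondecreasing function of $h$ alone. The zero sets therefore form a smooth family of compact hypersurfaces, which near their boundary move only in the $h$-direction. Ehresmann's theorem gives the required diffeomorphism. \qed

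\subsubsection*{Proof of Theorem \ref{thm:action}}

Let $\mcF$ be the foliation, $q$ its codimension, and $K=\lfloor s/5\rfloor$, which we may assume positive. Write $\R^s=V_1\times\dots\times V_K$ with $\dim V_j\geq5$. Choose an $\R^s$-valued one-form $\alpha$ on $M$ that restricts to a trivialization of $T\mcF$. Triangulate $M$ so that each closed simplex lies in a foliation chart.

We apply the holonomic approximation theorem \cite[Theorem 3.1.1]{EM} to the section $(0,\alpha)$ of $J^1(M,\R^s)$. After a $C^0$-small isotopy of the triangulation, it gives a map $f$ to $\R^s$, defined near the codimension-one skeleton, with $df$ as close to $\alpha$ as we like. Interpolating between $df$ and $\alpha$, we may assume that $\alpha=df$ near this skeleton.

Inside each open top-dimensional simplex choose a smooth compact domain whose interior contains the closure of the set where $\alpha$ has not been made equal to $df$. Let $D$ be the disjoint union of these domains. Near $D$ the foliation is defined by a submersion $y$ to $\R^q$. The map $\varphi_0=(y,f)$ is an immersion near $\partial D$, and $(dy,\alpha)$ is a trivialization of $TD$ that agrees with $d\varphi_0$ there.

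Proposition \ref{prop:filling} gives fields $W_j$ on $V_j$ and $X_j$ on $D$. Outside the interior of $D$, the map $f$ is a local diffeomorphism on each leaf. There we let $X_j$ be the field tangent to $\mcF$ with $df(X_j)=W_j$. These fields commute and are independent, because the $W_j$ are. The two definitions agree near $\partial D$. Hence $\rank(M)\geq K-1$. \qed

\end{document}
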